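\documentclass[11pt,leqno]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\numberwithin{equation}{section}

\title{On the Rankin-Selberg problem: the mean square of the convolution of two cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $Z(s)$ be the Rankin-Selberg zeta function of two Hecke cusp forms for the full modular group, holomorphic or not. We prove unconditionally that $\int_1^T|Z(\frac12+it)|^2dt\ll T^{5/3+\varepsilon}$. For distinct forms $Z(s)$ is a cuspidal $L$-function of degree four, and the classical exponent is $2$. The proof amplifies the whole continuous spectrum at once. For holomorphic forms we deduce that the error term in the Rankin-Selberg problem is $O(x^{3/7+\varepsilon})$ in mean square, and we obtain an asymptotic formula for the mean square of its Riesz means of order $\rho>3/10$.
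\end{abstract}

\section{Introduction and main results}

Let $\varphi_1$ and $\varphi_2$ be Hecke cusp forms for $SL_2(\mathbb Z)$, each of them either holomorphic or a Maass form. Their Hecke eigenvalues $\lambda_1(n)$, $\lambda_2(n)$ are real, and we scale them so that the Ramanujan conjecture reads $|\lambda_i(n)|\le d(n)$. Put
$$
c_n=\sum_{m^2|n}\lambda_1\Big(\frac n{m^2}\Big)\lambda_2\Big(\frac n{m^2}\Big),\qquad
Z(s)=\sum_{n=1}^\infty\frac{c_n}{n^{s}}=\zeta(2s)\sum_{n=1}^\infty\frac{\lambda_1(n)\lambda_2(n)}{n^{s}}.
$$
By the method of Rankin \cite{R} and Selberg \cite{S}, $Z(s)$ extends to the complex plane with at most a simple pole at $s=1$. Let $C$ be the residue there. For $\rho\ge0$ the error term $\Delta_\rho(x)$ is given by
\begin{equation}\label{def}
\frac1{\Gamma(\rho+1)}\sum_{n\le x}(x-n)^\rho c_n
=\frac{Cx^{\rho+1}}{\Gamma(\rho+2)}+\frac{Z(0)x^\rho}{\Gamma(\rho+1)}+\Delta_\rho(x).
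\end{equation}
The Rankin-Selberg problem asks for the size of $\Delta_0(x)$. The classical estimate is $O(x^{3/5})$, and the exponent expected by Ivi\'c \cite{I1} is $3/8$.

Most of the literature concerns $\varphi_1=\varphi_2$. Ivi\'c, Matsumoto and Tanigawa \cite{IMT} evaluated the mean square of $\Delta_1(x)$, and Tanigawa, Zhai and Zhang \cite{TZZ} evaluated its third, fourth and fifth moments. As $\rho$ decreases, the functional equation no longer suffices, and the mean square of $\Delta_\rho(x)$ is governed by
$$
I(T)=\int_1^T|Z(\tfrac12+it)|^2dt .
$$
The approximate functional equation and the mean value theorem for Dirichlet polynomials give
\begin{equation}\label{trivial}
I(T)\ll T^{2+\varepsilon}.
\end{equation}
When $\varphi_1=\varphi_2$ one can do better, because $Z(s)$ is then the product of $\zeta(s)$ and an $L$-function of degree three. This factorization underlies the mean square estimates of Ivi\'c \cite{I2}, the first improvement of $3/5$ by Huang \cite{Hu}, and the exponent $4/7$ of Dasgupta, Leung and Young \cite{DLY}.

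For distinct forms there is no such factorization: by Ramakrishnan \cite{Ra}, $Z(s)$ is the $L$-function of a cusp form on $GL(4)$. Blomer, Jana and Nelson \cite{BJN} proved the Weyl-type estimate
\begin{equation}\label{bjn}
I(T+T^{1/3})-I(T)\ll T^{4/3+\varepsilon}.
\end{equation}
However, adding up \eqref{bjn} over adjacent intervals only returns \eqref{trivial}, and we know of no smaller exponent for $I(T)$ in the literature. Our main result supplies one.

\begin{thm}
For any two Hecke cusp forms $\varphi_1,\varphi_2$ for $SL_2(\mathbb Z)$, holomorphic or not, we have
\begin{equation}\label{main}
\int_1^T|Z(\tfrac12+it)|^2dt\ll T^{5/3+\varepsilon}.
\end{equation}
\end{thm}

\begin{rem}
The Lindel\"of hypothesis would give the exponent $1$, so \eqref{main} covers one third of the distance from \eqref{trivial} to the expected truth. The same proportion is covered in degree three by \cite{DLY}, where $3/2$ is lowered to $4/3$. Our exponent contains no loss from the Ramanujan conjecture or from Selberg's eigenvalue conjecture.
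\end{rem}

In the applications we keep to holomorphic forms.

\begin{thm}
Suppose $\varphi_1,\varphi_2$ are holomorphic and $1/2<\sigma<1$ is fixed. With $\theta=10(1-\sigma)/3$ we have
\begin{equation}\label{strip}
\int_1^T|Z(\sigma+it)|^2dt=T\sum_{n=1}^\infty\frac{c_n^2}{n^{2\sigma}}
+O\big(T^{\theta+\varepsilon}+T^{(1+\theta)/2+\varepsilon}\big).
\end{equation}
This is an asymptotic formula when $\sigma>7/10$.
\end{thm}

\begin{thm}
Suppose $\varphi_1,\varphi_2$ are holomorphic. If $0\le\rho\le3/10$, then
\begin{equation}\label{upper}
\int_1^X\Delta_\rho^2(x)dx\ll X^{(13+8\rho)/7+\varepsilon}.
\end{equation}
If $3/10<\rho\le1$, then for some $\delta=\delta(\rho)>0$ we have
\begin{equation}\label{asymp}
\int_1^X\Delta_\rho^2(x)dx=\frac{2(2\pi)^{-2\rho-2}}{7+6\rho}
\Big(\sum_{n=1}^\infty\frac{c_n^2}{n^{(5+2\rho)/4}}\Big)X^{(7+6\rho)/4}
+O\big(X^{(7+6\rho)/4-\delta}\big).
\end{equation}
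\end{thm}

\begin{rem}
With \eqref{trivial} in place of \eqref{main}, the two asymptotic formulas require $\sigma>3/4$ and $\rho>1/2$, and the bound for $\rho=0$ is $X^{2+\varepsilon}$. For $\rho=1$ and $\varphi_1=\varphi_2$ the main term in \eqref{asymp} is that of \cite{IMT}.
\end{rem}

Rankin and Selberg worked with an arbitrary cusp form $\sum a(n)e(nz)$ of weight $\kappa$, for which
\begin{equation}\label{general}
c_n=\sum_{m^2|n}|a(n/m^2)|^2(n/m^2)^{1-\kappa}.
\end{equation}
Expansion in a Hecke basis writes \eqref{general} as a finite linear combination of the sequences considered above, including those with $\varphi_1\ne\varphi_2$. Theorems 1 and 3 therefore have the following consequence.

\begin{cor}
Let $Z(s)$ and $\Delta_0(x)$ be formed with the coefficients \eqref{general} of any holomorphic cusp form for $SL_2(\mathbb Z)$, not necessarily an eigenform. Then
$$
\int_1^T|Z(\tfrac12+it)|^2dt\ll T^{5/3+\varepsilon},\qquad
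\int_1^X\Delta_0^2(x)dx\ll X^{13/7+\varepsilon}.
$$
\end{cor}

\begin{rem}
We do not reach the conjectured order $X^{7/4}$ for the mean square of $\Delta_0(x)$, and we prove no new pointwise bound. For a single eigenform $\varphi_1=\varphi_2$ our results are not new, since \cite{DLY} and Bourgain's bound for $\zeta(s)$ in \cite{Bo} give $I(T)\ll T^{23/14+\varepsilon}$. The advance lies in the general case, where $\zeta(s)$ cannot be split off.
\end{rem}

Let us describe the proof of Theorem 1. We multiply $\varphi_1$ by the conjugate of a distant translate of $\varphi_2$. The product $F$ is bounded, and its projection to the continuous spectrum has squared norm at least about $T^{-2}(I(2T)-I(T))$. This is another proof of \eqref{trivial}. It is wasteful, because the cusp forms ought to carry nearly all of the norm. Now the Hecke operator of index $p^2$ acts on the Eisenstein series by $1+2\cos(2t\log p)$, whose average over $p$ is close to $1$ \emph{for every} $t\in[T,2T]$. On a typical cusp form the average is close to $0$. A product $B$ of such averages thus preserves the Eisenstein series that matter to us, while the norm of $BF$ can be shown to be small. Exceptional eigenvalues of congruence subgroups enter this last estimate, and we remove their effect by an induction based on positivity.

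The choice of $F$, and the estimation of its Hecke correlations by regrouping four factors, are due to Venkatesh \cite{V2} and Michel and Venkatesh \cite{MV}; see also Bernstein and Reznikov \cite{BR}. In \cite{V2} and \cite{MV} the amplifier is fitted to a single form. That the Hecke eigenvalues at squares single out Eisenstein series and dihedral forms is familiar from \cite{V1}. The use of positivity to extrapolate a bound for the exceptional spectrum goes back to Deshouillers and Iwaniec \cite{DI}.

\medskip\noindent{\bf Notation.} We write $e(u)=e^{2\pi iu}$. The letter $\varepsilon$ stands for an arbitrarily small positive number, which may change from line to line. Implied constants may depend on $\varphi_1,\varphi_2,\varepsilon,\sigma,\rho$ and the integer $J$ of Section 3. They never depend on the level $\ell$.

%===========================================================================
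\section{Preliminary Lemmas}

Let $G=PSL_2(\mathbb R)$, $\Gamma=PSL_2(\mathbb Z)$, $K=PSO(2)$, and
$$
n(u)=\begin{pmatrix}1&u\\0&1\end{pmatrix},\qquad
a(v)=\begin{pmatrix}v^{1/2}&0\\0&v^{-1/2}\end{pmatrix}.
$$
We give $K$ and each of the spaces $\mathcal M_\ell=\Gamma_0(\ell)\backslash G$ the invariant measure of total mass $1$. All norms and inner products refer to these measures.

The form $\varphi_i$ corresponds to the function on $\mathcal M_1$ given by
\begin{equation}\label{fourier}
\phi_i(n(u)a(v)k)=\chi_i(k)\sum_{m\ne0}\frac{\lambda_i(|m|)}{\sqrt{|m|}}W_i(mv)e(mu),
\end{equation}
where $\chi_i$ is a character of $K$. It is bounded and decays exponentially in the cusp. If $\varphi_i$ is holomorphic of weight $\kappa_i$, then $W_i(y)=y^{\kappa_i/2}e^{-2\pi y}$ for $y>0$ and $W_i(y)=0$ for $y<0$. If $\varphi_i$ is a Maass form, then $\chi_i=1$, and $W_i$ is even or odd with $W_i(y)=\sqrt yK_{i\mu}(2\pi y)$ for $y>0$, where $\mu$ is real. In both cases
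\begin{equation}\label{W}
\Big(y\frac d{dy}\Big)^jW_i(y)\ll_j|y|^{5/12}e^{-|y|}\qquad(j\ge0).
\end{equation}
We fix $y_0\ge1$ such that $W_1$ and $W_2$ are positive on $[y_0,\infty)$.

The Hecke operators act on functions on $\mathcal M_1$ by
$$
\mathcal T_nF(x)=\frac1{\sqrt n}\sum_{ad=n}\ \sum_{b\bmod d}
F\Big(\frac1{\sqrt n}\begin{pmatrix}a&b\\0&d\end{pmatrix}x\Big).
$$
They are self-adjoint, and they satisfy $\mathcal T_n\phi_i=\lambda_i(n)\phi_i$ and
\begin{equation}\label{hecke}
\mathcal T_m\mathcal T_n=\sum_{d|(m,n)}\mathcal T_{mn/d^2}.
\end{equation}
With $\psi(\ell)=[\Gamma:\Gamma_0(\ell)]=\ell\prod_{p|\ell}(1+1/p)$, let
$$
\mathcal S_\ell F(x)=\frac1{\psi(\ell)}\sum_{\gamma\in\Gamma_0(\ell)\backslash\Gamma}F(a(\ell)\gamma x)
$$
be the average over the primitive matrices of determinant $\ell$. Then $\mathcal S_\ell\mathcal S_{\ell'}=\mathcal S_{\ell\ell'}$ for $(\ell,\ell')=1$, and
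\begin{align}
\mathcal T_n&=n^{-1/2}\sum_{d^2|n}\psi(n/d^2)\mathcal S_{n/d^2},\label{TS}\\
\langle\mathcal S_\ell F,F\rangle&=\int_{\mathcal M_\ell}F(a(\ell)x)\overline{F(x)}dx.\label{fold}
\end{align}

\begin{lem}
Let $\vartheta=7/64$. On the orthogonal complement of the constants in $L^2(\mathcal M_1)$, the operator $\mathcal T_n$ has norm at most $d(n)n^\vartheta$. For every $\ell$, the spectrum of the Laplacian on $\Gamma_0(\ell)\backslash\mathbb H$ below $1/4$ consists of the simple eigenvalue $0$ and finitely many eigenvalues $1/4-\nu^2$ with $0<\nu\le\vartheta$.
\end{lem}

\begin{proof}
In view of the spectral decomposition, these are the theorems of Deligne \cite{D} for holomorphic forms and of Kim and Sarnak \cite{KS} for Maass forms.
\end{proof}

We denote by $\mathcal E_\ell$ an orthonormal basis of eigenfunctions for the eigenvalues in $(0,1/4)$. The eigenvalue of $u\in\mathcal E_\ell$ is written $1/4-\nu_u^2$. For $Y=e^r>1$ put
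\begin{equation}\label{mehler}
\omega_\nu(Y)=P_{-1/2+\nu}(\cosh r)
=\frac{\sqrt2}\pi\int_0^r\frac{\cosh\nu w}{\sqrt{\cosh r-\cosh w}}dw,
\end{equation}
the second equality being Mehler's formula for the Legendre function.

\begin{lem}
Suppose $Y\ge3$. Uniformly for $0\le\nu\le\vartheta$ we have
\begin{equation}\label{omega}
Y^{\nu-1/2}\ll\omega_\nu(Y)\ll Y^{\nu-1/2}\log Y.
\end{equation}
If $\Psi_1,\Psi_2\in L^2(\mathcal M_\ell)$ are right $K$-invariant, then
\begin{align}
\int_{\mathcal M_\ell}\Psi_1(x)\overline{\Psi_2(xa(Y))}dx
={}&\langle\Psi_1,1\rangle\overline{\langle\Psi_2,1\rangle}
+\sum_{u\in\mathcal E_\ell}\omega_{\nu_u}(Y)\langle\Psi_1,u\rangle\overline{\langle\Psi_2,u\rangle}\label{mix}\\
&+O\big(\|\Psi_1\|\|\Psi_2\|Y^{-1/2}\log Y\big)\nonumber
\end{align}
with an absolute implied constant. Moreover,
\begin{equation}\label{coef}
\int_{\mathcal M_1}\phi_i(x)\overline{\phi_i(xa(Y))}dx\ll Y^{-1/2}\log Y.
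\end{equation}
\end{lem}

\begin{proof}
For $r\ge1$ and $0\le w\le r$ we have $\cosh r-\cosh w\asymp e^r\min(1,r-w)$. Inserting this in \eqref{mehler} gives \eqref{omega}, where the lower bound comes from $r-1\le w\le r$. We also see that $|\omega_\nu(Y)|\le\omega_0(Y)$ when $\nu$ is purely imaginary.

Since $\Psi_1$ is $K$-invariant, we may replace $\Psi_2(xa(Y))$ in \eqref{mix} by $\int_K\Psi_2(xka(Y))dk$. This is the mean of $\Psi_2$ over a hyperbolic circle of radius $\log Y$. Taking this mean multiplies a Laplace eigenfunction of eigenvalue $1/4-\nu^2$ by $\omega_\nu(Y)$; see Chapter 1 of \cite{Iw}. Hence it is an operator of norm at most $\omega_0(Y)$ on the spectral subspace belonging to $[1/4,\infty)$, and \eqref{mix} follows from Lemma 2.1.

The integral in \eqref{coef} is $\|\phi_i\|^2\omega_{i\mu}(Y)$ for a Maass form. For a holomorphic form it is the matrix coefficient of a lowest weight vector, namely $\|\phi_i\|^2(2\sqrt Y/(1+Y))^{\kappa_i}$.
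\end{proof}

For a character $\chi$ of $K$, let $E_\chi(x,s)$ be the Eisenstein series obtained by summing the function $n(u)a(v)k\mapsto v^s\chi(k)$ over $\Gamma_\infty\backslash\Gamma$ and continuing in $s$.

\begin{lem}
For real $t$, the function $E_\chi(\cdot,\frac12+it)$ is an eigenfunction of $\mathcal T_n$ with eigenvalue $\sum_{ad=n}(a/d)^{it}$. If $F$ is smooth on $\mathcal M_1$ and decays exponentially in the cusp, then
\begin{equation}\label{bessel}
\int_{-\infty}^\infty\sum_\chi\Big|\int_{\mathcal M_1}F(x)E_\chi(x,\tfrac12+it)dx\Big|^2dt\ll\|F\|^2
\end{equation}
with an absolute implied constant.
\end{lem}

\begin{proof}
Decompose $F$ under $K$ and apply the spectral theorem in each even weight, discarding the discrete spectrum. The measure on the continuous spectrum is the same in all weights. For this theorem and for the Hecke eigenvalues, see Sections 4 and 6 of \cite{DFI}.
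\end{proof}

\begin{lem}
If $\exp((\log V)^{3/4})\le P<Q\le V$ and $|t|\le V$, then
$$
\sum_{P<p\le Q}p^{-1-it}\ll\frac{\log V}{1+|t|}+(\log V)^{-2}.
$$
\end{lem}

\begin{proof}
This consequence of the Vinogradov-Korobov zero-free region is contained in Lemma 2 of \cite{MR}.
\end{proof}

If both forms are holomorphic, then $c_n\ll n^\varepsilon$ by \cite{D}, and
$$
(2\pi)^{-2s}\Gamma\Big(s+\frac{|\kappa_1-\kappa_2|}2\Big)\Gamma\Big(s+\frac{\kappa_1+\kappa_2}2-1\Big)Z(s)
$$
is invariant under $s\mapsto1-s$. We write this as
\begin{equation}\label{FE}
Z(s)=\Theta(s)Z(1-s),\qquad|\Theta(\sigma+it)|\sim(|t|/2\pi)^{2-4\sigma}\quad(|t|\to\infty).
\end{equation}

\begin{lem}
Suppose $\varphi_1,\varphi_2$ are holomorphic and $2<r\le3$ is fixed. There is a real constant $\beta$ such that, for $x\ge1$,
$$
\Delta_r(x)=\frac{x^{(3+6r)/8}}{(2\pi)^{r+1}}\sum_{n=1}^\infty\frac{c_n}{n^{(5+2r)/8}}
\cos\big(8\pi\sqrt[4]{nx}+\beta\big)+O\big(x^{(1+6r)/8}\big).
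$$
\end{lem}

\begin{proof}
This is the Voronoi formula attached to \eqref{FE} in its range of absolute convergence, with the kernel replaced by its leading term. See \cite{CN} and \cite{Ha}, and \cite{IMT} for the case $\varphi_1=\varphi_2$.
\end{proof}

%==========================================================================
\section{Proof of Theorem 1}

For $Y\ge3$ we define a function on $\mathcal M_1$ by
$$
F_Y(x)=\phi_1(x)\overline{\phi_2(xa(Y))}.
$$
Let $P$ be large. For $j\ge1$ let $\mathcal P_j$ be the set of primes in $(2^{j-1}P,2^jP]$, and put
$$
H_j=\sum_{p\in\mathcal P_j}\frac1p,\qquad
A_j=\frac1{H_j}\sum_{p\in\mathcal P_j}\frac{\mathcal T_{p^2}}p,\qquad
B_J=A_1A_2\cdots A_J,
$$
where $B_0$ is the identity. For fixed $j$ we have $H_j\asymp1/\log P$. We shall estimate $\|B_JF_Y\|$ from above and from below.

\subsection{An upper bound for $\|B_JF_Y\|$}

The aim of this subsection is the following result.

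\begin{thm}
Suppose $J\ge0$ is a fixed integer and $Y=P^{6J+6}$. Then
\begin{equation}\label{thm4}
\|B_JF_Y\|^2\ll P^{-J+\varepsilon}.
\end{equation}
\end{thm}

By \eqref{hecke} and \eqref{TS} there is a finite expansion
$$
B_J^2=\sum_\ell b_J(\ell)\mathcal S_\ell,\qquad b_J(\ell)\ge0.
$$

\begin{lem}
We have
$$
\sum_\ell b_J(\ell)\ll P^{2J},\qquad\sum_\ell b_J(\ell)\ell^{-3/4}\ll P^{-J+\varepsilon}.
$$
\end{lem}

\begin{proof}
The first sum is the eigenvalue of $B_J^2$ on the constants, on which $\mathcal T_{p^2}$ acts by $p+1+1/p$. This gives the first bound.

For the second, write $\Lambda(\sum b(\ell)\mathcal S_\ell)=\sum b(\ell)\ell^{-3/4}$. The sets $\mathcal P_j$ are disjoint, so $\Lambda(B_J^2)=\prod_{j\le J}\Lambda(A_j^2)$. By \eqref{TS} we have $\Lambda(\mathcal T_n)\ll n^{-1/4+\varepsilon}$. Also $\mathcal T_{p^2}\mathcal T_{q^2}=\mathcal T_{p^2q^2}$ for $p\ne q$, and $\mathcal T_{p^2}^2=\mathcal T_{p^4}+\mathcal T_{p^2}+\mathcal T_1$. Therefore
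$$
\Lambda(A_j^2)\ll H_j^{-2}\Big(\sum_{p,q\in\mathcal P_j}(pq)^{-3/2+\varepsilon}
+\sum_{p\in\mathcal P_j}p^{-2}\Big)\ll P^{-1+\varepsilon},
$$
and the lemma follows.
\end{proof}

Next we introduce
$$
\Psi_{i,\ell}(x)=\phi_i(a(\ell)x)\overline{\phi_i(x)}\qquad(i=1,2).
$$
This is a function on $\mathcal M_\ell$. It is right $K$-invariant, and it is bounded uniformly in $\ell$. Put
$$
\mathcal D_J(Y;\phi_1,\phi_2)=\sum_\ell b_J(\ell)\sum_{u\in\mathcal E_\ell}
\omega_{\nu_u}(Y)\langle\Psi_{1,\ell},u\rangle\overline{\langle\Psi_{2,\ell},u\rangle}.
$$

\begin{lem}
For all $Y\ge3$ we have
\begin{equation}\label{identity}
\|B_JF_Y\|^2=\mathcal D_J(Y;\phi_1,\phi_2)+O\big(P^{-J+\varepsilon}+P^{2J}Y^{-1/2}\log Y\big).
\end{equation}
\end{lem}

\begin{proof}
As $B_J$ is self-adjoint, $\|B_JF_Y\|^2=\sum_\ell b_J(\ell)\langle\mathcal S_\ell F_Y,F_Y\rangle$. We use \eqref{fold} and group the two factors $\phi_1$ together, and likewise the two factors $\phi_2$. This gives
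$$
\langle\mathcal S_\ell F_Y,F_Y\rangle
=\int_{\mathcal M_\ell}\Psi_{1,\ell}(x)\overline{\Psi_{2,\ell}(xa(Y))}dx,
$$
to which \eqref{mix} applies. By \eqref{fold}, M\"obius inversion of \eqref{TS} and Lemma 2.1,
$$
\langle\Psi_{i,\ell},1\rangle=\langle\mathcal S_\ell\phi_i,\phi_i\rangle
=\|\phi_i\|^2\frac{\sqrt\ell}{\psi(\ell)}\sum_{d^2|\ell}\frac{\mu(d)}d\lambda_i\Big(\frac\ell{d^2}\Big)
\ll\ell^{-3/8},
$$
because $\vartheta<1/8$. Hence
$$
\langle\mathcal S_\ell F_Y,F_Y\rangle
=\sum_{u\in\mathcal E_\ell}\omega_{\nu_u}(Y)\langle\Psi_{1,\ell},u\rangle\overline{\langle\Psi_{2,\ell},u\rangle}
+O\big(\ell^{-3/4}+Y^{-1/2}\log Y\big).
$$
Multiplying by $b_J(\ell)$ and summing by Lemma 3.1, we obtain \eqref{identity}.
\end{proof}

Under Selberg's eigenvalue conjecture $\mathcal D_J$ vanishes, and Theorem 4 is already proved. Without it, we read \eqref{identity} in both directions.

\begin{proof}[Proof of Theorem 4]
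Write $Y_J=P^{6J+6}$. Assume first that $\phi_1=\phi_2=\phi$, and abbreviate $\mathcal D_J(Y)=\mathcal D_J(Y;\phi,\phi)$. Every term of this sum is non-negative. By \eqref{omega} we have
$$
\omega_\nu(Y_{J+1})\ll P^{6\vartheta-3+\varepsilon}\omega_\nu(Y_J)\qquad(0<\nu\le\vartheta),
$$
and consequently
\begin{equation}\label{extrap}
\mathcal D_{J+1}(Y_{J+1})\ll P^{6\vartheta-3+\varepsilon}\mathcal D_{J+1}(Y_J).
\end{equation}

We show by induction on $J$ that
\begin{equation}\label{ind}
\mathcal D_J(Y_J)\ll P^{-J+\varepsilon}.
\end{equation}
For $J=0$ this follows from \eqref{identity}, since $F_Y$ is bounded uniformly in $Y$. Suppose \eqref{ind} holds for some $J$, and let $F=F_{Y_J}$. Then \eqref{identity} gives
$$
\|B_JF\|^2\ll P^{-J+\varepsilon}.
$$
Write $F=c+F^0$, where $c$ is a constant and $F^0$ has mean zero. The Hecke operators respect this orthogonal decomposition. By \eqref{coef} we have $|c|^2\ll P^{-6J-6+\varepsilon}$. By Lemma 2.1 the norm of $A_{J+1}$ on functions of mean zero is $O(P^{2\vartheta})$. Thus
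\begin{align*}
\|B_{J+1}F\|^2&=\|B_{J+1}c\|^2+\|A_{J+1}B_JF^0\|^2\\
&\ll P^{2J+2}|c|^2+P^{4\vartheta}\|B_JF\|^2\ll P^{4\vartheta-J+\varepsilon}.
\end{align*}
Now apply \eqref{identity} with $J+1$ in place of $J$, but still with $Y=Y_J$. Its error term is $O(P^{-J-1+\varepsilon})$, so that
$$
\mathcal D_{J+1}(Y_J)\ll P^{4\vartheta-J+\varepsilon}.
$$
Together with \eqref{extrap} this yields
$$
\mathcal D_{J+1}(Y_{J+1})\ll P^{10\vartheta-3-J+\varepsilon}\ll P^{-J-1+\varepsilon},
$$
because $10\vartheta<2$. The induction is complete.

For arbitrary $\phi_1,\phi_2$, the weights $b_J(\ell)\omega_{\nu_u}(Y)$ are non-negative. Hence Cauchy's inequality and \eqref{ind} give
$$
|\mathcal D_J(Y_J;\phi_1,\phi_2)|
\le\mathcal D_J(Y_J;\phi_1,\phi_1)^{1/2}\mathcal D_J(Y_J;\phi_2,\phi_2)^{1/2}\ll P^{-J+\varepsilon}.
$$
One more application of \eqref{identity} proves \eqref{thm4}.
\end{proof}

\subsection{The continuous spectrum of $F_Y$}

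\begin{lem}
Suppose $T$ is large and $Y=(T/10\pi y_0)^2$. Then for $T\le t\le2T$ we have
$$
\sum_\chi\Big|\int_{\mathcal M_1}F_Y(x)E_\chi(x,\tfrac12+it)dx\Big|^2
\gg\frac{|Z(\frac12+it)|^2}{T^2\log^2T}.
$$
\end{lem}

\begin{proof}
For $k\in K$ write $ka(Y)=n(\xi)a(\eta)k'$ with $k'\in K$, so that $\xi+i\eta=k(iY)$. Then $n(u)a(y)ka(Y)=n(u+y\xi)a(y\eta)k'$, and \eqref{fourier} gives
$$
\int_0^1F_Y(n(u)a(y)k)du=\chi_1(k)\overline{\chi_2(k')}\sum_{m\ne0}
\frac{\lambda_1(|m|)\lambda_2(|m|)}{|m|}W_1(my)W_2(m\eta y)e(-m\xi y).
$$
Unfolding the Eisenstein series for large $\Re s$, we find
\begin{equation}\label{unfold}
\int_{\mathcal M_1}F_Y(x)E_\chi(x,s)dx
=\frac3\pi\,\frac{Z(s)}{\zeta(2s)}\int_K\chi(k)\chi_1(k)\overline{\chi_2(k')}\,\mathcal I(s,k)dk,
\end{equation}
where
$$
\mathcal I(s,k)=\int_{-\infty}^\infty W_1(y)W_2(\eta y)e(-\xi y)|y|^{s-2}dy.
$$
By \eqref{W}, $\mathcal I(s,k)$ is holomorphic for $\Re s>1/6$ and continuous in $k$. So \eqref{unfold} remains true at $s=\frac12+it$. Parseval's identity on $K$ shows that the sum in the lemma equals
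$$
\frac9{\pi^2}\Big|\frac{Z(\frac12+it)}{\zeta(1+2it)}\Big|^2\int_K|\mathcal I(\tfrac12+it,k)|^2dk.
$$
Since $\zeta(1+2it)\ll\log T$, it remains to prove that the last integral is $\gg T^{-2}$.

For $k=\left(\begin{smallmatrix}\cos\tau&-\sin\tau\\ \sin\tau&\cos\tau\end{smallmatrix}\right)$ we have
$$
\xi=\frac{(Y^2-1)\sin\tau\cos\tau}{Y^2\sin^2\tau+\cos^2\tau},\qquad
\eta=\frac Y{Y^2\sin^2\tau+\cos^2\tau}.
$$
We keep only those $k$ with $\frac14Y^{-1/2}\le\tau\le\frac12Y^{-1/2}$. They form a set of measure $\asymp T^{-1}$, on which
$$
Y^{1/2}\le\xi\le5Y^{1/2},\qquad3\le\eta\le17,\qquad y_*:=\frac t{2\pi\xi}\in[y_0,10y_0].
$$
The substitution $y=\pm y_*e^w$ gives
$$
\mathcal I(\tfrac12+it,k)=y_*^{it}\sum_\pm\int_{-\infty}^\infty V_\pm(w)e^{it(w\mp e^w)}dw,
$$
where $V_\pm(w)$ is the value of $W_1(y)W_2(\eta y)|y|^{-1/2}$ at $y=\pm y_*e^w$. Uniformly in $k$ and $t$, we have $V_\pm^{(j)}(w)\ll_je^{-|w|/3}$ by \eqref{W}, and $V_+(0)\gg1$ by the choice of $y_0$.

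The only stationary point is $w=0$ for the upper sign, and the second derivative of $w-e^w$ there is $-1$. We isolate a fixed neighbourhood of this point by a smooth partition of unity. Elsewhere $1/(1\mp e^w)$ and its derivative are bounded, so an integration by parts gives a contribution $O(1/t)$. The method of stationary phase now shows that
$$
|\mathcal I(\tfrac12+it,k)|=(2\pi/t)^{1/2}V_+(0)+O(1/t)\gg T^{-1/2}.
$$
Squaring and integrating over our set of $k$ completes the proof.
\end{proof}

\subsection{Proof of Theorem 1}

Fix $J\ge1$ and let $T$ be large. Take $Y$ as in Lemma 3.3 and
$$
P=Y^{1/(6J+6)}\asymp T^{1/(3J+3)}.
$$
By Lemma 2.3, $A_j$ multiplies $E_\chi(\cdot,\frac12+it)$ by the number
$$
A_j(t)=1+\frac2{H_j}\Re\sum_{p\in\mathcal P_j}p^{-1-2it},
$$
which does not depend on $\chi$. Lemma 2.4 with $V=4T$ gives
$$
A_j(t)=1+O(1/\log T)\ge1/2\qquad(1\le j\le J,\ T\le t\le2T).
$$
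We apply \eqref{bessel} to $B_JF_Y$, move $B_J$ onto the Eisenstein series, and retain only $T\le t\le2T$. By Lemma 3.3 and Theorem 4,
$$
\int_T^{2T}|Z(\tfrac12+it)|^2dt\ll T^2\log^2T\,\|B_JF_Y\|^2
\ll T^{2+\varepsilon}P^{-J}\ll T^{\frac53+\frac1{3J+3}+\varepsilon}.
$$
Since $J$ may be taken as large as we please, summation over dyadic intervals proves Theorem 1.

%============================================================================
\section{Proofs of Theorem 2 and Theorem 3}

In this section both forms are holomorphic. The deductions follow classical lines; compare \cite{I2}.

\subsection{Proof of Theorem 2}

Let $s=\sigma+it$ with $T\le t\le2T$, and let $N=T^{5/3}$. Mellin inversion and a shift of the contour give $Z(s)=Z_1(s)+Z_2(s)$, where
\begin{align*}
Z_1(s)&=\sum_{n=1}^\infty c_nn^{-s}e^{-n/N},\\
Z_2(s)&=-C\,\Gamma(1-s)N^{1-s}-\frac1{2\pi i}\int_{\Re w=\frac12-\sigma}Z(s+w)\Gamma(w)N^wdw.
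\end{align*}
Note that $N^{2-2\sigma}=T^\theta$. By the mean value theorem for Dirichlet series,
$$
\int_T^{2T}|Z_1(s)|^2dt=\sum_{n=1}^\infty(T+O(n))\frac{c_n^2}{n^{2\sigma}}e^{-2n/N}
=T\sum_{n=1}^\infty\frac{c_n^2}{n^{2\sigma}}+O(T^{\theta+\varepsilon}).
$$
By Cauchy's inequality, the exponential decay of the gamma function and Theorem 1,
$$
\int_T^{2T}|Z_2(s)|^2dt\ll1+N^{1-2\sigma}T^{5/3+\varepsilon}\ll T^{\theta+\varepsilon}.
$$
The cross term is therefore $\ll(T+T^\theta)^{1/2}T^{\theta/2+\varepsilon}$. Summing over dyadic intervals we get \eqref{strip}.

\subsection{The Mellin transform of $\Delta_\rho(x)$}

For $x>0$ put
$$
\Delta_\rho^*(x)=\Delta_\rho(x)+\frac{Z(0)x^\rho}{\Gamma(\rho+1)},\qquad
Z_\rho(s)=\frac{\Gamma(s)Z(s)}{\Gamma(s+\rho+1)}.
$$
For fixed $0<\sigma<1/2$ and $T\ge1$, the functional equation \eqref{FE} and Theorem 2 give
\begin{equation}\label{left}
\int_T^{2T}|Z_\rho(\sigma+it)|^2dt\ll T^{2-2\rho-8\sigma+\varepsilon}\big(T+T^{10\sigma/3}\big).
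\end{equation}

\begin{lem}
Suppose $0<\sigma<1$ and $Z_\rho$ is square integrable on the line $\Re s=\sigma$. Then $x^{-\rho-\sigma}\Delta_\rho^*(x)$ belongs to $L^2(dx/x)$, and on this line
$$
\int_0^\infty\Delta_\rho^*(x)x^{-s-\rho-1}dx=Z_\rho(s)
$$
in the sense of Plancherel's theorem.
\end{lem}

\begin{proof}
Let $D_\rho(x)$ be the left side of \eqref{def}. For $\Re s>1$ the beta integral gives $\int_0^\infty D_\rho(x)x^{-s-\rho-1}dx=Z_\rho(s)$. If $w\in C_c^\infty(0,\infty)$ has Mellin transform $\tilde w$, it follows that
$$
\int_0^\infty D_\rho(x)w(x)x^{-\rho-1}dx=\frac1{2\pi i}\int_{\Re s=2}Z_\rho(s)\tilde w(s)ds.
$$
We move the contour to $\Re s=\sigma$. Subtracting the residue at $s=1$ replaces $D_\rho$ by $\Delta_\rho^*$. As $w$ is arbitrary, the lemma follows from Plancherel's theorem.
\end{proof}

\subsection{Proof of Theorem 3}

Suppose first that $0\le\rho\le3/10$, and take $\sigma$ slightly larger than $3(1-\rho)/7$. Then $\sigma>3/10$ and $2-2\rho-14\sigma/3<0$. So Lemma 4.1 applies by \eqref{left}, and
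$$
\int_1^X\Delta_\rho^*(x)^2dx\ll X^{1+2\rho+2\sigma}.
$$
This proves \eqref{upper}.

From now on let $3/10<\rho\le1$, let $X$ be large, and put
$$
\alpha=\frac{3+6\rho}8,\qquad M=X^{1/400},\qquad N=X^{1/10},\qquad U=X^{1/4}M.
$$
We approximate $\Delta_\rho$ on $[X,2X]$ by its local average $\mathcal A\Delta_\rho$, where
$$
\mathcal Af(x)=\int_{-1}^1(1-|v|)f\big(x(1+v/U)\big)dv.
$$

On the line $\sigma=3/10$ the right side of \eqref{left} is $\ll T^{3/5-2\rho+\varepsilon}$, and $-2<3/5-2\rho<0$. Thus Lemma 4.1 applies on this line. Passing from $\Delta_\rho^*$ to $\Delta_\rho^*-\mathcal A\Delta_\rho^*$ multiplies the transform by
$$
\int_{-1}^1(1-|v|)\big(1-(1+v/U)^{s+\rho}\big)dv\ll\min(1,|s|/U).
$$
By Plancherel's theorem,
$$
\int_0^\infty(\Delta_\rho^*-\mathcal A\Delta_\rho^*)^2x^{-2\rho-8/5}dx\ll U^{3/5-2\rho+\varepsilon}.
$$
Since $\Delta_\rho^*(x)-\Delta_\rho(x)\ll x^{\alpha-1/8}$ for $x\ge1$, we conclude that
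\begin{equation}\label{smooth}
\int_X^{2X}(\Delta_\rho-\mathcal A\Delta_\rho)^2dx\ll X^{1+2\alpha+\varepsilon}M^{3/5-2\rho}.
\end{equation}

Next we evaluate $\mathcal A\Delta_\rho$. Let $\beta$ be the constant of Lemma 2.5 for $r=\rho+2$, and define
$$
\mathcal R(x;y,z)=-\frac{x^\alpha}{(2\pi)^{\rho+1}}\sum_{y<n\le z}\frac{c_n}{n^{(5+2\rho)/8}}
\cos\big(8\pi\sqrt[4]{nx}+\beta\big).
$$
Let $Q(x)$ be the contribution of $n\le N$ to the main term in Lemma 2.5. For $x\asymp X$ we have
$$
\Delta_{\rho+2}(x)=Q(x)+O(X^{\alpha+3/2}N^{-1/8}),\qquad
Q''(x)=\mathcal R(x;0,N)+O(X^{\alpha-1/4}N).
$$
Now $\Delta_{\rho+2}''=\Delta_\rho$, and with $h=x/U$ we have
$$
\mathcal A(f'')(x)=h^{-2}\big(f(x+h)-2f(x)+f(x-h)\big).
$$
We apply this identity to $f=\Delta_{\rho+2}-Q$. As $h^{-2}\asymp X^{-3/2}M^2$ and $N^{1/8}=M^5$, we obtain
\begin{equation}\label{AR}
\mathcal A\Delta_\rho(x)=\mathcal A\mathcal R(x;0,N)+O(X^\alpha M^{-1})\qquad(X\le x\le2X).
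\end{equation}

For distinct $m,n\le N$ we have $|\sqrt[4]m-\sqrt[4]n|\gg N^{-3/4}$. Hence, for any interval $L\subset[X/2,3X]$ and $0\le y<z\le N$, the first derivative test gives
\begin{equation}\label{R2}
\int_L\mathcal R^2(x;y,z)dx=\frac1{2(2\pi)^{2\rho+2}}\sum_{y<n\le z}\frac{c_n^2}{n^{(5+2\rho)/4}}
\int_Lx^{2\alpha}dx+O(X^{2\alpha+3/4}N^2).
\end{equation}
By \eqref{R2} and Cauchy's inequality,
$$
\int_X^{2X}\big(\mathcal A\mathcal R(x;M,N)\big)^2dx\ll X^{1+2\alpha}M^{-1/4}.
$$
For the terms with $n\le M$, the mean value theorem gives
$$
\mathcal A\mathcal R(x;0,M)-\mathcal R(x;0,M)
\ll\frac{X^{\alpha+1/4}}U\sum_{n\le M}\frac{|c_n|}{n^{(3+2\rho)/8}}\ll X^\alpha M^{-3/8}.
$$
Combining the last two estimates with \eqref{smooth} and \eqref{AR}, we find $\delta_1=\delta_1(\rho)>0$ such that
$$
\int_X^{2X}\big(\Delta_\rho(x)-\mathcal R(x;0,M)\big)^2dx\ll X^{1+2\alpha-\delta_1}.
$$

Finally we use \eqref{R2} with $y=0$ and $z=M$. Extending the sum there to infinity changes it by $O(M^{-1/4})$. By Cauchy's inequality, for some $\delta>0$,
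$$
\int_X^{2X}\Delta_\rho^2(x)dx=\frac1{2(2\pi)^{2\rho+2}}\sum_{n=1}^\infty\frac{c_n^2}{n^{(5+2\rho)/4}}
\int_X^{2X}x^{2\alpha}dx+O(X^{1+2\alpha-\delta}).
$$
Since $1+2\alpha=(7+6\rho)/4$, summation over dyadic intervals gives \eqref{asymp}. This proves Theorem 3.

%==============================================================================
\begin{thebibliography}{99}

\bibitem{BR} J. Bernstein and A. Reznikov, Subconvexity bounds for triple $L$-functions and representation theory, Ann. of Math. {\bf 172} (2010), 1679--1718.

\bibitem{BJN} V. Blomer, S. Jana and P. D. Nelson, The Weyl bound for triple product $L$-functions, Duke Math. J. {\bf 172} (2023), 1173--1234.

\bibitem{Bo} J. Bourgain, Decoupling, exponential sums and the Riemann zeta function, J. Amer. Math. Soc. {\bf 30} (2017), 205--224.

\bibitem{CN} K. Chandrasekharan and R. Narasimhan, Functional equations with multiple gamma factors and the average order of arithmetical functions, Ann. of Math. {\bf 76} (1962), 93--136.

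\bibitem{DLY} A. Dasgupta, W. H. Leung and M. P. Young, The second moment of the $GL_3$ standard $L$-function on the critical line, arXiv:2407.06962.

\bibitem{D} P. Deligne, La conjecture de Weil I, Publ. Math. IH\'ES {\bf 43} (1974), 273--307.

\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, Kloosterman sums and Fourier coefficients of cusp forms, Invent. Math. {\bf 70} (1982), 219--288.

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, The subconvexity problem for Artin $L$-functions, Invent. Math. {\bf 149} (2002), 489--577.

\bibitem{Ha} J. L. Hafner, On the representation of the summatory functions of a class of arithmetical functions, in: Analytic Number Theory, Lecture Notes in Math. {\bf 899}, Springer, 1981, 148--165.

\bibitem{Hu} B. Huang, On the Rankin-Selberg problem, Math. Ann. {\bf 381} (2021), 1217--1251.

\bibitem{I1} A. Ivi\'c, Large values of certain number-theoretic error terms, Acta Arith. {\bf 56} (1990), 135--159.

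\bibitem{I2} A. Ivi\'c, On some mean square estimates in the Rankin-Selberg problem, Appl. Anal. Discrete Math. {\bf 1} (2007); arXiv:math/0603013.

\bibitem{IMT} A. Ivi\'c, K. Matsumoto and Y. Tanigawa, On Riesz means of the coefficients of the Rankin-Selberg series, Math. Proc. Cambridge Philos. Soc. {\bf 127} (1999), 117--131.

\bibitem{Iw} H. Iwaniec, Spectral Methods of Automorphic Forms, 2nd ed., Amer. Math. Soc., 2002.

\bibitem{KS} H. Kim and P. Sarnak, Refined estimates towards the Ramanujan and Selberg conjectures, Appendix 2 to H. Kim, J. Amer. Math. Soc. {\bf 16} (2003), 139--183.

\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, A note on the Liouville function in short intervals, arXiv:1502.02374.

\bibitem{MV} P. Michel and A. Venkatesh, The subconvexity problem for $GL_2$, Publ. Math. IH\'ES {\bf 111} (2010), 171--271.

\bibitem{Ra} D. Ramakrishnan, Modularity of the Rankin-Selberg $L$-series, and multiplicity one for $SL(2)$, Ann. of Math. {\bf 152} (2000), 45--111.

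\bibitem{R} R. A. Rankin, Contributions to the theory of Ramanujan's function $\tau(n)$ and similar arithmetical functions II, Proc. Cambridge Philos. Soc. {\bf 35} (1939), 357--372.

\bibitem{S} A. Selberg, Bemerkungen \"uber eine Dirichletsche Reihe, die mit der Theorie der Modulformen nahe verbunden ist, Arch. Math. Naturvid. {\bf 43} (1940), 47--50.

\bibitem{TZZ} Y. Tanigawa, W. Zhai and D. Zhang, On the Rankin-Selberg problem: higher power moments of the Riesz mean error term, Sci. China Ser. A {\bf 51} (2008), 148--160.

\bibitem{V1} A. Venkatesh, ``Beyond endoscopy'' and special forms on $GL(2)$, J. Reine Angew. Math. {\bf 577} (2004), 23--80.

\bibitem{V2} A. Venkatesh, Sparse equidistribution problems, period bounds and subconvexity, Ann. of Math. {\bf 172} (2010), 989--1094.

\end{thebibliography}

\end{document}
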